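\documentclass[11pt]{amsart}
\usepackage{amsfonts, amsthm, amsmath, amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\def\A{\mathcal{A}}
\def\C{\mathbb{C}}
\def\F{\mathbb{F}}
\def\HH{\mathfrak{H}}
\def\OO{\mathcal{O}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\bs}{\backslash}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thmm}{Theorem}
\newtheorem*{conj}{Conjecture}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title{Reflective modular forms over all ground fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

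\begin{abstract}
We prove that, up to similarity, only finitely many lattices carry a reflective modular form. The statement covers quadratic lattices of signature $(n,2)$ over totally real fields and Hermitian lattices of signature $(n,1)$ over CM fields, with all fields and all $n\geq 2$ taken together. The forms may have zeros and poles of any order. This proves a conjecture made by Nikulin in 2007, along with its unitary analogue. It also covers signature $(2,2)$, where the denominator functions of moonshine live and where reflectivity generalizes the genus zero property.

Restricting a reflective form to its own mirrors shows that the mirrors must cross often. We combine this with the height gap theorem to bound the dimension and the degree of the field. A uniform version of Borel's density theorem then produces a configuration of mirrors of bounded size, which determines the lattice up to finite ambiguity.
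\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

Our subject is the scarcity of automorphic forms whose zeros and poles lie on mirrors of reflections. Such forms supply the denominator formulas for the Lie algebras of moonshine, and their existence is a higher dimensional version of the genus zero property. We show that they occur on only finitely many lattices, even when the ground field and the dimension are allowed to vary.

The first example comes from the modular function $J(\tau)=\sum c(n)q^n=q^{-1}+196884q+\cdots$ on the upper half-plane $\HH$. The Koike--Norton--Zagier identity
\[ J(\sigma)-J(\tau)=p^{-1}\prod_{m>0,\,n\in\Z}(1-p^mq^n)^{c(mn)}\qquad(p=e^{2\pi i\sigma},\ q=e^{2\pi i\tau}) \]
is the denominator formula of the monster Lie algebra \cite{B92}. Because $J$ is a Hauptmodul, the left side vanishes only on the graphs $\sigma=\gamma\tau$ with $\gamma\in SL_2(\Z)$. Each graph is the fixed locus of the involution $(\sigma,\tau)\mapsto(\gamma\tau,\gamma^{-1}\sigma)$, which is a reflection of the even unimodular lattice of signature $(2,2)$. A modular form whose divisor is supported on such fixed loci is called \emph{reflective}, and so is a lattice that carries one.

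Carnahan \cite{C12} showed that for each element $g$ of the monster, with McKay--Thompson series $T_g$, the function $T_g(\sigma)-T_g(\tau)$ is a Borcherds product and the denominator of a generalized Kac--Moody algebra. These functions are again reflective. He also recorded the expectation that identities of this kind, in any weight and level, give only finitely many interesting cases. Borcherds \cite{B95} had asked about the finiteness of products of singular weight, and these too are now known to be reflective \cite{WW}.

Gritsenko and Nikulin formulated a finiteness conjecture for reflective lattices over $\Z$ \cite[Conjecture 2.2.1]{GN98}. Their model was the theory of arithmetic reflection groups in real hyperbolic space. There, finiteness for a fixed dimension and a fixed degree of the ground field dates from 1980 \cite{N80}, but it took more than twenty-five years to bound the degree in all dimensions \cite{LMR06,ABSW08,N07}. Once that had been done, Nikulin proposed the corresponding statement for automorphic forms \cite[Conjecture 15]{N}.

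\begin{conj}
Consider quadratic lattices over rings of integers of totally real fields, of signature $(n,2)$ at one real place and definite at the others. Taking all $n\geq3$ and all fields together, only finitely many similarity classes carry a holomorphic reflective modular form of positive weight.
\end{conj}

The closest results in the literature concern the smallest ground fields.
\begin{itemize}
\item Ma \cite{M18} proved finiteness over $\Z$ for $n\geq 4$, provided the vanishing orders are at most a fixed multiple of the weight. Li and Wang \cite{LW} proved finiteness results over $\Z$ for forms of bounded vanishing order, for all $n\geq3$.
\item Wang \cite{W} proved finiteness for even lattices over $\Z$ that split two hyperbolic planes, and showed that holomorphic reflective forms over $\Z$ require $n\leq26$. There are also classifications under further hypotheses, such as Scheithauer's \cite{S06}.
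\item Maeda \cite{Mae} formulated a unitary analogue over imaginary quadratic fields, and proved it in part.
\end{itemize}
These arguments use expansions at cusps, or compare the volume of the mirrors with the volume of the whole quotient. Over a totally real field other than $\Q$ there are no cusps. The comparison of volumes gives nothing if the multiplicities are large compared with the weight. We look instead at how the mirrors meet one another, and this leads to an inequality in which the weight does not appear.

\section{Main results}

By a lattice we mean a quadratic lattice as in the conjecture, or a Hermitian lattice over a CM field that has signature $(n,1)$ at one archimedean place and is definite at the others. In both cases we allow every $n\geq2$. The lattice determines a symmetric domain $D$ of dimension $n$. It is reflective if some meromorphic modular form, for some subgroup of finite index in its isometry group, has a nonzero divisor in $D$ supported on mirrors. Details are in Section \ref{sec:setup}.

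\begin{thmm} (Theorem \ref{thm:main})
Taking all ground fields and all $n\geq2$ together, there are only finitely many similarity classes of reflective lattices. In particular, Nikulin's conjecture and its unitary analogue are true.
\end{thmm}

The next statement is the counterpart of the finiteness theorem for maximal arithmetic hyperbolic reflection groups. Here an arithmetic group is a group of automorphisms of $D$ commensurable with the isometry group of a lattice. It need not be a congruence group.

\begin{thmm} (Theorem \ref{thm:groups})
There is a finite list of arithmetic groups with the following property. If the mirrors of an arithmetic group support the nonzero divisor of a modular form, then the group is conjugate to a subgroup of a member of the list.
\end{thmm}

Both results come from a geometric statement.

\begin{thmm} (Theorems \ref{thm:bounded} and \ref{thm:narrow})
The dimension and the degree of the ground field of a reflective lattice are bounded. There is an absolute constant $R$ such that, for every reflective lattice, the reflections in the mirrors that meet some ball of radius $R$ in $D$ already act irreducibly.
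\end{thmm}

One step of the proof is a compactness argument, so we do not obtain an explicit list.

\section{Summary}

In section 3, we restrict a reflective form to each of its mirrors, using the quasi-pullback of \cite{B95}, and compare degrees. A mirror has negative normal bundle, so the crossings between mirrors must carry a definite amount of volume. This is a form of relative proportionality, which M\"oller and Toledo \cite{MT15} used to study negative curves on a fixed Shimura surface. In three low dimensional cases the cusps also contribute, and we estimate their contribution.

In section 4, we bound the volume of the crossings from above. The number of mirrors near a point is polynomial in the dimension and the degree, whereas tubes around crossings have exponentially large volume. The idea of bounding the degree with Breuillard's height gap theorem \cite{Br11} comes from the arithmetic Margulis lemma of \cite{FHR}, which Fisher and Hurtado \cite{FH} applied to real hyperbolic reflection groups. We apply it to only three reflections at a time, and use the polynomial method of \cite{DGS77} to get a bound valid in every dimension. Our density lemma is a variant of the limit arguments for invariant random subgroups in \cite{A17,G18}.

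In section 5, we find the bounded configuration of mirrors and deduce finiteness. The configuration plays the role of Nikulin's narrow part of a polyhedron \cite{N80}, and we recover the ground field from it by Vinberg's cyclic products \cite{V67}. We then return to genus zero groups.

Section 6 lists some open problems.

\section{Reflective forms}

Throughout the paper, $C$ denotes a positive absolute constant, which may change from one occurrence to the next.

\subsection{Lattices and mirrors} \label{sec:setup}

Let $K\subset\R$ be a totally real number field of degree $d$. In the \emph{orthogonal case} we set $E=K$ and $\F=\R$. In the \emph{unitary case}, $E\subset\C$ is a totally imaginary quadratic extension of $K$, and $\F=\C$. Let $V$ be an $E$-vector space of dimension $N$ with a Hermitian form $\ip{\,}{\,}$, linear in the first variable. We assume that $V_\infty=V\otimes_E\F$ has signature $(n,2)$ in the orthogonal case and $(n,1)$ in the unitary case, with $n\geq2$, and that $V$ is positive definite at the other archimedean places. A \emph{lattice} is a finitely generated $\OO_E$-submodule $L$ that spans $V$. Two lattices are \emph{similar} if they become isometric when one form is multiplied by a totally positive element of $K$.

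In the unitary case, let $\widetilde D$ be the cone of negative vectors in $V_\infty$. In the orthogonal case, extend the form bilinearly, and let $\widetilde D$ be a component of $\{z\in V_\infty\otimes\C \mid \ip zz=0,\ \ip z{\bar z}<0\}$. Set $D=\widetilde D/\C^\times$. We write $U(L)$ for the group of isometries of $L$ that preserve $\widetilde D$, and $G$ for the group of automorphisms of $D$ induced by isometries of $V_\infty$. A \emph{modular form} of weight $k$ is a nonzero meromorphic function on $\widetilde D$, homogeneous of degree $-k$, that is a quotient of two holomorphic modular forms (holomorphic at the cusps) for a subgroup of finite index in $U(L)$. Fractional weights and multipliers of finite order are covered by passing to a power.

For a positive line $v\subset V_\infty$, let $\hat v$ be a unit vector in $v$, let $p_v$ be the orthogonal projection onto $v$, and let $D_v\subset D$ be the hypersurface orthogonal to $v$. A \emph{reflection} with \emph{root line} $v$ and \emph{mirror} $D_v$ is an isometry $1-(1-\xi)p_v$ with $\xi\neq1$. If it lies in $U(L)$, then $v$ is defined over $E$ and $\xi$ is a root of unity in $E$.

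\begin{defn}
Let $W\subset U(L)$ be generated by reflections and normalized by a subgroup of finite index in $U(L)$. Let $\Delta$ be the set of root lines of reflections in $W$. We call $(L,W)$ a \emph{reflective pair} if there is a modular form whose divisor in $D$ is a nonzero combination $\sum_{v\in\Delta}m_vD_v$. A lattice is \emph{reflective} if it belongs to a reflective pair.
\end{defn}

We fix a reflective pair, and choose a reflection $s_v\in W$ for each $v\in\Delta$. Write $\OO_E[W]\subset\End(L)$ for the $\OO_E$-span of $W$. Since $1-\xi$ divides the order of $\xi$, there is a positive integer $c$ depending only on $d$ such that
\begin{equation} \label{eq:integral}
cp_v\in\OO_E[W]\quad\text{for all }v\in\Delta,\qquad\text{with } c=6 \text{ if } d=1.
\end{equation}

Set $t(v,w)=\tr(p_vp_w)=|\ip{\hat v}{\hat w}|^2\in K$. Two root lines \emph{cross} if $t(v,w)<1$. For distinct lines this means that $D_{vw}=D_v\cap D_w$ is nonempty, and the intersection is then transverse. Two distinct root lines are \emph{parallel} if $t(v,w)=1$. In that case $w$ is spanned by $\hat v+u$, with $u\in v^\perp$ nonzero and isotropic. If $d\geq2$, then $V$ is definite at some place, so it is anisotropic and there are no parallel pairs.

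A point $x\in D$ amounts to an orthogonal splitting $V_\infty=V_+\oplus V_-$ into positive and negative definite subspaces. Reversing the sign on $V_-$ gives a norm $\|\cdot\|_x$, with $|\ip ab|\leq\|a\|_x\|b\|_x$. We scale the invariant metric on $D$ so that the distance $\rho=\rho(x,v)$ from $x$ to $D_v$ satisfies $\sinh\rho=\|\hat v_-\|_x$. Then $\|\hat v\|_x^2=\cosh2\rho$, and $s_v^{\pm1}$ has operator norm at most $e^{2\rho}$. If $x\in D_v$ and $\hat v+u$ spans a parallel line $w$, then
\begin{equation} \label{eq:parallel}
\|u\|_x=\sqrt2\,\sinh\rho(x,w).
\end{equation}

\begin{defn}
Let $S(x,R)=\{v\in\Delta\mid\rho(x,v)\leq R\}$, and let $\A(x,R)$ be the unital \emph{real} algebra generated by the $p_v$ with $v\in S(x,R)$. The pair $(L,W)$ is \emph{$R$-narrow} if $\A(x,R)=\End_\F(V_\infty)$ for some $x\in D$.
\end{defn}

The sets $S(x,R)$ are finite by \eqref{eq:integral}. Working with the real algebra will let us recover $E$, and not just $K$, in the unitary case.

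\subsection{Restriction to a mirror}

Let $\Psi$ be a modular form of weight $k$ with nonzero divisor $\sum m_vD_v$. Choose a neat subgroup $\Gamma\subset U(L)$ of finite index that normalizes $W$ and for which $\Psi$ is modular. Subscripts on $\Gamma$ denote stabilizers. By neatness, an element of $\Gamma$ that preserves a positive definite $E$-subspace acts trivially on it.

Let $\lambda$ be the tautological line bundle on $D$, and let $\Omega$ be its invariant Chern form. We measure an $l$-dimensional complex submanifold with $\Omega^l$, and set
\[ \mu=\vol(\Gamma\bs D),\qquad\mu_v=\vol(\Gamma_v\bs D_v),\qquad\mu_{vw}=\vol(\Gamma_{vw}\bs D_{vw}). \]
Sums over $v$, or over ordered crossing pairs $(v,w)$, run over $\Gamma$-orbits. When $v$ is fixed, sums over $w$ run over $\Gamma_v$-orbits of root lines crossing $v$. By reduction theory \cite{BH62}, these volumes and sums are finite. We put
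\[ Q=\sum_vm_v^2\mu_v>0. \]

A power of $\lambda$ extends to an ample bundle on the Baily--Borel compactification of each of these quotients, compatibly with the maps between them \cite{BB66}. The top self-intersection of $\lambda$ is the volume \cite{Mu77}. Hence the divisor of a modular form has degree equal to the weight times the volume, provided we count any components in the boundary. We apply this to $\Psi$ and to
\[ \Psi_v=\bigl(\Psi(z)/\ip z{\hat v}^{m_v}\bigr)\big|_{D_v}. \]
This is a modular form of weight $k+m_v$ for $\Gamma_v$, and each $w$ crossing $v$ contributes $m_wD_{vw}$ to its divisor.

The boundary is empty if $d\geq2$, is finite in the unitary case, and has one curve for each orbit of rational isotropic planes in the orthogonal case. So the boundary of $\Gamma_v\bs D_v$ contains a divisor only if $d=1$ and we are in one of three \emph{exceptional cases}:
\[ \text{(a) unitary, } n=2;\qquad\text{(b) orthogonal, } n=3;\qquad\text{(c) orthogonal, } n=2. \]
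By a \emph{cusp} we will mean an isotropic $E$-line $I\subset V$ in cases (a) and (c), and an isotropic plane $I\subset V$ in case (b). The boundary divisors of $\Gamma_v\bs D_v$ correspond to the $\Gamma_v$-orbits of cusps $I\perp v$. Let $\beta_{vI}$ be the order of $\Psi_v$ along such a divisor, multiplied by the degree of the divisor.

The boundary of $\Gamma\bs D$ itself contains a divisor only if we are in case (c) and $V$ has an isotropic plane. We call this the \emph{split case}. There we shrink $\Gamma$ so that the compactification is a product of two curves, and write $B$ for the part of the divisor of $\Psi$ that lies in the boundary. In the split case only, we modify $\beta_{vI}$ by subtracting the multiplicity at $I$ of the pullback of $B$.

\begin{lem} \label{lem:degree}
We have
\[ Q\leq\sum_{(v,w)}m_vm_w\mu_{vw}+\sum_{(v,I)}m_v\beta_{vI}. \]
The last sum runs over $\Gamma$-orbits of pairs with $I\perp v$, and is empty outside the exceptional cases.
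\end{lem}
\begin{proof}
Outside the split case, taking degrees gives
\[ k\mu=\sum_vm_v\mu_v,\qquad(k+m_v)\mu_v=\sum_wm_w\mu_{vw}+\sum_I\beta_{vI}. \]
In the split case, $\lambda=\lambda_1+\lambda_2$ with $\lambda_i$ pulled back from the two factors, and $B$ is numerically equivalent to some $k_1\lambda_1+k_2\lambda_2$. A mirror is the graph of an isometry of $\HH$, so $\lambda_1$ and $\lambda_2$ have the same degree on it. Thus $B$ has degree $\frac12(k_1+k_2)\mu$, and its pullback to the mirror has degree $\frac12(k_1+k_2)\mu_v$. Both formulas therefore hold with $k$ replaced by $k-\frac12(k_1+k_2)$.

Multiply the second formula by $m_v$ and sum over $v$. By the first formula, the left side becomes $k^2\mu+Q\geq Q$.
\end{proof}

\subsection{The cusp terms}

This subsection concerns only the exceptional cases. For a cusp $I\perp v$ and $T\geq1$, consider the vectors $u\in I\otimes_E\F$ such that $\hat v+u$ spans a line in $\Delta$. Let $Y_{vI}(T)$ be the set of $x\in D_v$ at which those with $\|u\|_x\leq T$ span $I\otimes_E\F$.

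\begin{lem} \label{lem:cusp}
For every cusp $I$ and every $T\geq 1$,
\[ \sum_vm_v\beta_{vI}\leq\frac CT\sum_vm_v^2\vol\bigl(\Gamma_{vI}\bs Y_{vI}(T)\bigr), \]
where $v$ runs over $\Gamma_I$-orbits of root lines orthogonal to $I$.
\end{lem}
\begin{proof}
We may assume that some root line is orthogonal to $I$. For $u\in I\cap L$ and $x\in D_w$, the number $\ip{p_wu}u$ is at most $\|u\|_x^2$, and by \eqref{eq:integral} it lies in a fixed discrete set. So wherever a basis of $I\cap L$ is short enough, only mirrors orthogonal to $I$ occur.

\smallskip
\noindent\textbf{Cases (a) and (b).} Choose coordinates on $V_\infty$, and a section $z$ of $\widetilde D\to D$, as follows:
\[ \begin{array}{llll}
\text{(a)} & \ip zz=|z_2|^2-\im(z_1\bar z_3), & I^\perp=\{z_3=0\}, & z=(\omega,\zeta,1);\\[2pt]
\text{(b)} & \ip zz=z_3^2-z_1z_2+z_4z_5, & I^\perp=\{z_1=z_5=0\}, & z=(\tau,\omega,\zeta,\tau\omega-\zeta^2,1).
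\end{array} \]
In case (a) put $y=1$ and $\phi=|\zeta|^2$. In case (b) put $y=\im\tau>0$ and $\phi=(\im\zeta)^2/y$. Then $D$ is the region where $h=\im\omega-\phi$ is positive, and $\Gamma_I$ preserves $h$. The intersection of $\Gamma$ with the unipotent radical of the stabilizer of $I$ is a discrete Heisenberg group. It fixes $\tau$ and the function $\Psi(z)$, and acts on $\zeta$ by a lattice of translations. Its center is generated by a translation $\omega\mapsto\omega+b$ with $b>0$, and fixes $I^\perp$ pointwise.

For $v\perp I$ we normalize $\hat v$ so that $\ip z{\hat v}=\zeta-a_v$. Here $a_v$ lies in a real plane $\Pi$, which is $\C$ in case (a) and $\R\tau+\R\cong\R^2$ in case (b). The points $a_v$ form a discrete periodic subset of $\Pi$. Let $\alpha$ be its area per point, and let $\bar m$ be the mean of $m_v$ over a period.

Put $q=e^{2\pi i\omega/b}$. Then $\Psi$ is meromorphic across $q=0$, of order $j$, say. By the first paragraph, the rest of its divisor near $q=0$ is $\sum m_v\{\zeta=a_v\}$. So each $\Psi_v$ has order $j$ along $q=0$, and the coefficient $\psi$ of $q^j$ in $\Psi$ has divisor $\sum m_v\{\zeta=a_v\}$. The function
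\[ \log|\psi|-2\pi j\phi/b=\lim_{h\to\infty}\bigl(\log|\Psi|+2\pi jh/b\bigr) \]
is doubly periodic in $\zeta$. Integrating its Laplacian over a period gives $j/b=\bar m/4\alpha$ in case (a), and $j/b=\bar m/2\alpha$ in case (b).

Let $b_v$ be the volume of $\Gamma_{vI}\bs\{x\in D_v\mid h\geq1\}$. Up to an absolute constant, $b_v$ is $b$ times the degree of the boundary divisor. Hence $\beta_{vI}=\kappa\bar mb_v/\alpha$, where $\kappa>0$ depends only on the case. Moreover $b_v$ is proportional to the number of translation classes in the $\Gamma_I$-orbit of $a_v$. In case (a) this holds because $\Gamma_I$ is unipotent. In case (b), that number is the index of the image of $\Gamma_{vI}$ in the image of $\Gamma_I$ in $SL(I)$. So $\bar m$ is the mean of the $m_v$ with weights $b_v$, and
\[ \sum_vm_v\beta_{vI}=\frac\kappa\alpha\,\bar m^2\sum_vb_v\leq\frac\kappa\alpha\sum_vm_v^2b_v. \]

It remains to show that $\vol(\Gamma_{vI}\bs Y_{vI}(T))\geq T^2b_v/C\alpha$. A reflection with root line $v\perp I$ acts on $\Pi$ as a rotation about $a_v$. These rotations and the translations generate a crystallographic group that preserves the set of all $a_v$. Such a group has at most six classes of rotation centers modulo its translation lattice $\Lambda$, so $\Lambda$ has covolume at most $6\alpha$. For $x\in D_v$ and $w\perp I$, equation \eqref{eq:parallel} reads
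\[ \|\hat w-\hat v\|_x^2=2|a_w-a_v|^2/yh. \]
In case (a), Minkowski's theorem now shows that $Y_{vI}(T)$ contains the region $h\geq C\alpha/T^2$ of $D_v$, which has volume $T^2b_v/C\alpha$ modulo $\Gamma_{vI}$. In case (b), the lattice $\Lambda$, evaluated at $\tau$, has a basis of vectors with $|a|^2\leq C\alpha y$ for all $\tau$ in a compact part of $SL(\Lambda)\bs\HH$ of at least half the total area. Since $\Gamma_{vI}$ acts on $\tau$ through a subgroup of finite index in $SL(\Lambda)$, the set $Y_{vI}(T)$ contains at least half of the same region.

\smallskip
\noindent\textbf{Case (c).} Take $\ip zz=z_3z_4-z_1z_2$, $I^\perp=\{z_4=0\}$, and $z=(z_1,z_2,z_1z_2,1)$ with $z_1,z_2\in\HH$. Put $y_i=\im z_i$ and $h=\sqrt{y_1y_2}$. For real $\theta$, define coordinates
\[ \zeta_\theta=\tfrac12(e^\theta z_1-e^{-\theta}z_2),\qquad\omega_\theta=\tfrac12(e^\theta z_1+e^{-\theta}z_2). \]
For $v\perp I$ we can write $\ip z{\hat v}=\zeta_\theta-a_v$ with $a_v$ real, and we call $\theta$ the slope of $v$. Lines of slopes $\theta$ and $\theta'$ have $t=\cosh^2(\theta-\theta')$, so by \eqref{eq:integral} distinct slopes differ by at least $1/C$.

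The group $\Gamma_I$ contains a lattice of real translations, of covolume $A$ for the measure $d\re\zeta_\theta\,d\re\omega_\theta$. This measure does not depend on $\theta$. The quotient of $\Gamma_I$ by these translations shifts the slopes freely, with finitely many orbits. The quotient is trivial in the split case and infinite cyclic otherwise.

For a given slope $\theta$, the set of $a_v$ is discrete, periodic, and stable under reflection in each of its points. It is therefore an arithmetic progression, with difference $\alpha_\theta$, say. Let $\bar m_\theta$ be the mean multiplicity, and put $f_\theta=\bar m_\theta/\alpha_\theta$. The group $\Gamma_{vI}$ is generated by a translation $\omega_\theta\mapsto\omega_\theta+b_\theta$ fixing $\zeta_\theta$, and there are $A/b_\theta\alpha_\theta$ translation classes of slope $\theta$.

Let $\varphi(y_1,y_2)$ be the mean of $-\log|\Psi|$ over real translations, on a region where $h$ is large. It is locally affine away from the rays $\im\zeta_\theta=0$ of the slopes. By Jensen's formula, $\varphi+\pi f_\theta|\im\zeta_\theta|$ is affine near the ray of slope $\theta$. Hence
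\[ \varphi=\pi\sum_\theta f_\theta\min(e^\theta y_1,e^{-\theta}y_2)+\nu_1y_1+\nu_2y_2+\nu_0. \]
Outside the split case, invariance under $\Gamma_I$ forces $\nu_1=\nu_2=0$. In the split case the sum is finite, and letting $y_i\to\infty$ shows that $\nu_1y_1+\nu_2y_2$ is $-\log$ of the absolute value of the monomial local equation of $B$.

Now let $v$ have slope $\theta$. As before, $\Psi$ is meromorphic in $\zeta_\theta$ and $q=e^{2\pi i\omega_\theta/b_\theta}$, and near $q=0$ the only mirrors are those of slope $\theta$. So $\Psi_v$ and $\Psi$ have the same order $j$ along $q=0$, and $\varphi=2\pi jh/b_\theta+O(1)$ on the ray. Comparing the two expressions, and removing the term due to $B$, we get
\[ \beta_{vI}=\frac{b_\theta}2\sum_{\theta'}f_{\theta'}e^{-|\theta-\theta'|}. \]
Let $\theta$ run over $\Gamma_I$-orbits of slopes and $\theta'$ over all slopes. Since the slopes are separated,
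\[ \sum_vm_v\beta_{vI}=\frac A2\sum_{\theta,\theta'}f_\theta f_{\theta'}e^{-|\theta-\theta'|}\leq CA\sum_\theta f_\theta^2\leq C\sum_vm_v^2\,\frac{b_{\theta(v)}}{\alpha_{\theta(v)}}. \]
Finally, \eqref{eq:parallel} shows that $Y_{vI}(T)$ is the horoball $h\geq\sqrt2\alpha_\theta/T$ in $D_v$. Its volume modulo $\Gamma_{vI}$ is an absolute constant times $Tb_\theta/\alpha_\theta$.
\end{proof}

\begin{lem} \label{lem:three}
If $x\in Y_{vI}(T)$ for three different cusps $I$, then $\A(x,T)=\End_\F(V_\infty)$.
\end{lem}
\begin{proof}
Let $u$ be one of the vectors in the definition of these sets, with $\|u\|_x\leq T$, and let $w$ be the line spanned by $\hat v+u$. By \eqref{eq:parallel}, $w\in S(x,T)$. So the algebra contains $(1-p_v)p_wp_v=\ip\cdot{\hat v}u$ and its adjoint $\ip\cdot u\hat v$. The vectors $u$ span $v^\perp$ over $\F$. Indeed, two isotropic lines span in case (a), three span in case (c), and in case (b) two of the three planes belong to the same ruling and are complementary. This settles the orthogonal cases.

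In case (a) we also need the algebra to contain $\C p_v$. It contains every $\ip u{u'}p_v$. Take nonzero vectors $u_1,u_2,u_3$ from the three cusps. The product $\ip{u_1}{u_2}\ip{u_2}{u_3}\ip{u_3}{u_1}$ is nonzero. Twice its real part is the Gram determinant of three vectors in a plane, which vanishes. So one of the factors is not real.
\end{proof}

\begin{prop} \label{prop:lower}
There is an absolute constant $R_0$ with the following property. Unless we are in an exceptional case and $(L,W)$ is $R_0$-narrow,
\[ Q\leq2\sum_{(v,w)}|m_vm_w|\,\mu_{vw}. \]
\end{prop}
\begin{proof}
Outside the exceptional cases this follows from Lemma \ref{lem:degree}. In an exceptional case, suppose the pair is not $T$-narrow. By Lemma \ref{lem:three}, $\sum_I\vol(\Gamma_{vI}\bs Y_{vI}(T))\leq2\mu_v$ for each $v$. By Lemma \ref{lem:cusp}, the last sum in Lemma \ref{lem:degree} is then at most $2CQ/T$. We take $R_0=T=\max(1,4C)$.
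\end{proof}

\section{Counting mirrors}

We now bound $\sum_w\mu_{vw}/\mu_v$ from above. The form $\Psi$ plays no part in this estimate.

\subsection{Mirrors near a point}

For a finite set $\Sigma\subset GL_3(E)$, put
\[ \operatorname{ht}(\Sigma)=\frac1{[E:\Q]}\sum_\nu[E_\nu:\Q_\nu]\,\log^+\max_{g\in\Sigma}\|g\|_\nu, \]
where $\nu$ runs over the places of $E$. The height gap theorem \cite{Br11} provides an absolute constant $\epsilon_0>0$ with the following property: if $\Sigma$ is symmetric, contains $1$, and satisfies $\lim_j\operatorname{ht}(\Sigma^j)/j<\epsilon_0$, then $\Sigma$ generates a virtually solvable group.

\begin{lem} \label{lem:count}
Let $0<\epsilon<\min(1,\epsilon_0/2)$ and $r=\epsilon d$. A subset $S\subset S(x,r)$ that contains no parallel pair has at most $Cd^2n^C$ elements.
\end{lem}
\begin{proof}
Let $\Theta$ be a finite set of real numbers with $1\notin\Theta$. Suppose $S'\subset\Delta$ has $t(v,w)\in\Theta$ for all distinct $v,w\in S'$. The polynomial $\prod_{a\in\Theta}(\tr(p_vX)-a)$ on the space of self-adjoint operators $X$ is nonzero at $p_v$, and vanishes at $p_w$ for the other $w\in S'$. These polynomials are therefore linearly independent, and
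\begin{equation} \label{eq:poly}
|S'|\leq(N^2+1)^{|\Theta|}.
\end{equation}
If $d=1$, the numbers $t(v,w)$ for $v,w\in S$ lie in $\frac1{36}\Z\cap[0,\cosh^22]$, and we are done. From now on let $d\geq2$.

\smallskip
\noindent\textbf{Step 1:} \emph{Any three reflections $s_v$ with $v\in S$ generate a virtually abelian group.} Their root lines span a nondegenerate subspace of $V$ of dimension at most three, on which the group acts faithfully. The group preserves a lattice there, and is bounded at the definite places. At the remaining place, a word of length $j$ has norm at most $e^{2rj}$. So for the set $\Sigma$ consisting of $1$, the generators and their inverses, $\operatorname{ht}(\Sigma^j)\leq2\epsilon j+O(1)$. Hence the group is virtually solvable. It embeds in a compact group at a definite place, so it is virtually abelian.

\smallskip
\noindent\textbf{Step 2:} \emph{There is an absolute finite set $\Theta\not\ni1$ such that, for linearly independent $v,w,w'\in S$, at least one of $t(v,w)$ and $t(v,w')$ lies in $\Theta$.} We put $0$, $\frac14$ and $\frac12$ in $\Theta$. We may then assume both numbers are nonzero, so that the three reflections generate an irreducible subgroup of $U(3)$ at a definite place.

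Suppose this subgroup has a nonscalar abelian normal subgroup. Then it is monomial in an orthonormal basis $e_1,e_2,e_3$. The root line of a monomial reflection is spanned by some $e_i$, or by some $e_i-\xi e_j$ with $|\xi|=1$. Two distinct such lines have $t\in\{0,\frac14,\frac12\}$ unless they have the same two-element support. Three independent lines cannot all have the same two-element support, so the claim holds in this case.

Otherwise, by Step 1 the scalars have finite index. The group is then finite, since its determinants form a finite group. By Jordan's theorem the index of the scalars is absolutely bounded. The elements $s_v$, $s_w$ and $s_vs_w$ each have an eigenvalue $1$, so their orders are bounded. If $\xi,\xi'$ are the nontrivial eigenvalues of $s_v,s_w$, then on our three dimensional space
\[ \tr(s_vs_w)=1+\xi+\xi'+(1-\xi)(1-\xi')\,t(v,w). \]
This leaves finitely many values for $t(v,w)$, and we add those other than $1$ to $\Theta$.

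\smallskip
\noindent\textbf{Step 3:} \emph{A plane $P\subset V$ contains at most $Cd^2$ lines of $S$.} If $P$ is positive definite, the corresponding reflections generate a finite group. Its image in $PGL(P)$ is cyclic, dihedral, or of order at most $60$. An element of order $j$ in this image forces $2\cos(2\pi/j)\in E$, so $j\leq Cd^2$. Each nontrivial element fixes at most two lines, and the bound follows.

Otherwise we may assume $P$ has signature $(1,1)$ and contains at least three lines of $S$. The positive lines of $P\otimes_E\C$ form a hyperbolic plane, with a distance $\ell$ given by $\cosh^2\ell=t$, and $s_v$ acts as a nontrivial rotation about $v$. Any three of these rotations generate a virtually abelian group. It has no fixed point in the plane or on its boundary, so it preserves a geodesic. Hence all the centers lie on one geodesic, and the reflections have order two.

For two centers at distance $\ell$, the number $e^{2\ell}$ is an eigenvalue of $s_vs_w$. It is an algebraic integer of degree at most $2d$, and its conjugates other than $e^{\pm2\ell}$ lie on the unit circle. Dobrowolski's lower bound for the Mahler measure \cite{D79} gives $\ell\geq1/Cd$. On the other hand $\cosh\ell\leq\|\hat v\|_x\|\hat w\|_x\leq\cosh2r$. So there are at most $1+2Cdr$ centers.

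\smallskip
Join distinct $v,w\in S$ by an edge when $t(v,w)\notin\Theta$. By Step 2, a vertex and all its neighbors lie in one plane. By Step 3 the valence is at most $Cd^2$. So $S$ has an independent subset with at least $|S|/(1+Cd^2)$ elements, and we apply \eqref{eq:poly} to it.
\end{proof}

\subsection{A uniform density lemma}

Let $H$ be a connected semisimple Lie group without compact factors, acting irreducibly on a finite dimensional real or complex normed space $Z$. Furstenberg \cite{F76} showed that, for any finite dimensional representation of such a group, an invariant probability measure on the projective space is supported on fixed points. Applying this to exterior powers, we see that an invariant probability measure on the set of subspaces of $Z$ is supported on $\{0,Z\}$.

An \emph{invariant random set} is a family of subsets $X_y\subset Z\setminus\{0\}$, indexed by a probability space with a measure-preserving action of $H$, such that $X_{gy}=gX_y$. We require $\{y\mid X_y\cap O\neq\emptyset\}$ to be measurable for every open set $O$.

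\begin{lem} \label{lem:density}
For each $\eta>0$ there is a number $T$, depending only on $H$, $Z$ and $\eta$, such that for every invariant random set the following event has probability less than $\eta$: the set $X_y$ contains a vector of norm at most $1$, but its vectors of norm less than $T$ do not span $Z$.
\end{lem}
\begin{proof}
The closed subsets of $Z$ form a compact metrizable space in the Chabauty--Fell topology, and $H$ acts on it by homeomorphisms. Let $\mathcal F_T$ consist of the closed sets that meet the unit sphere and whose vectors of norm less than $T$ do not span $Z$. Each $\mathcal F_T$ is closed, and they decrease as $T$ grows. On the event in the statement, the closure of $[1,\infty)\cdot X_y$ belongs to $\mathcal F_T$.

If the lemma fails, we therefore have invariant probability measures $\nu_j$ with $\nu_j(\mathcal F_j)\geq\eta$. A weak limit $\nu$ is invariant and satisfies $\nu(\bigcap_T\mathcal F_T)\geq\eta$. Taking the span is an equivariant Borel map to the set of subspaces, and it sends $\bigcap_T\mathcal F_T$ to proper nonzero subspaces. This contradicts Furstenberg's result.
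\end{proof}

As a first application, we show that crossings cannot concentrate where parallel mirrors crowd together.

\begin{lem} \label{lem:clean}
There is an absolute constant $r_1>0$ such that, for every crossing pair $(v,w)$, at least three quarters of the volume of $\Gamma_{vw}\bs D_{vw}$ consists of points $x$ for which $S(x,r_1)$ contains no line parallel to $w$.
\end{lem}
\begin{proof}
We may assume $d=1$. Let $\mathcal N$ be the set of nonzero isotropic $u\in w^\perp$ such that $\hat w+u$ spans a line $w_u\in\Delta$. By \eqref{eq:parallel}, we need an absolute $\delta>0$ such that, at three quarters of the points $x$, all $u\in\mathcal N$ have $\|u\|_x>\delta$. By \eqref{eq:integral}, a product of three projections has trace in $\frac1{216}\OO_E$. Every nonzero element of $\OO_E$ has absolute value at least $1$.

If $n=2$, then $D_{vw}$ is a point $x$, with $V_+=v+w$. A vector $u\in\mathcal N$ cannot lie in $V_-$, so it is not orthogonal to $v$. Hence
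\[ \|u\|_x^2\geq|\ip u{\hat v}|^2=t(w_u,v)+t(w,v)-2\re\tr(p_wp_{w_u}p_v)\geq\tfrac1{216}. \]

Now let $n\geq3$. Since $\tr(p_wp_{w_{u'}}p_{w_u})=1+\ip u{u'}$, any two elements of $\mathcal N$ are orthogonal or satisfy $|\ip u{u'}|\geq\frac1{216}$. Fix $o\in D_{vw}$. Let $Z$ be the sum of the negative space of $o$ and a positive line orthogonal to that space and to $v+w$. Let $\pi$ be the orthogonal projection onto $Z$. Let $H\subset H'$ be the identity components of the groups of isometries of determinant one of $Z$ and of $(v+w)^\perp$. So $H$ is $SO(1,2)^0$ or $SU(1,1)$, whatever $n$ is.

Take $T$ from Lemma \ref{lem:density} with $\eta=\frac14$, and choose $\delta$ with $2\delta^2T^2\leq\frac1{216}$. The sets $X_g=\delta^{-1}\pi(g\mathcal N)$, for $g\in H'/\Gamma_{vw}$, form an invariant random set. For isotropic $u$ we have $\|u\|_o/\sqrt2\leq\|\pi u\|_o\leq\|u\|_o$. So the vectors of $X_g$ of norm less than $T$ come from mutually orthogonal isotropic vectors. Since $Z^\perp$ is positive definite, their span contains no positive vector, and is never all of $Z$.

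It follows that $X_g$ meets the unit ball with probability less than $\frac14$. For the other $g$, every $u\in\mathcal N$ has $\|u\|_x>\delta$ at $x=g^{-1}o$. This point is uniformly distributed in $\Gamma_{vw}\bs D_{vw}$.
\end{proof}

\subsection{Bounds on the dimension and the degree}

Fix once and for all an $\epsilon$ as in Lemma \ref{lem:count} with $2\epsilon\leq r_1$, and keep the notation $r=\epsilon d$. Call $x\in D_{vw}$ \emph{clean} for $(v,w)$ if $S(x,2r)$ contains no line parallel to $w$. All points are clean if $d\geq2$, and at least three quarters are clean if $d=1$. With the constant from Lemma \ref{lem:count}, set
\[ M=M(n,d)=\frac{Cd^2n^C}{\cosh^{n-1}(\epsilon d)-1}. \]

\begin{lem} \label{lem:tubes}
Fix $v\in\Delta$. For each $w$ crossing $v$, let $Y_w\subset D_{vw}$ be a measurable set of clean points, with $\gamma Y_w=Y_{\gamma w}$ for $\gamma\in\Gamma_v$. Let $Y\subset D_v$ be a $\Gamma_v$-invariant measurable set that contains every point of $D_v$ at distance at most $r$ from a point of some $Y_w$. Then
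\[ \sum_w\vol(\Gamma_{vw}\bs Y_w)\leq M\vol(\Gamma_v\bs Y). \]
In particular,
\begin{equation} \label{eq:upper}
\sum_w\mu_{vw}\leq\tfrac43M\mu_v.
\end{equation}
\end{lem}
\begin{proof}
Put $l=n-1$. The volume of the normal tube of radius $r$ in $D_v$ over a subset of $D_{vw}$ is the volume of the subset multiplied by $\cosh^lr-1$ in the orthogonal case, and by $\cosh^{2l}r-1$ in the unitary case. Indeed, the radial densities are proportional to $\sinh\rho\cosh^{l-1}\rho$ and $\sinh\rho\cosh^{2l-1}\rho$. The constant is found by letting $r\to0$. The factor is then asymptotic to $l$ times the $\Omega$-area of a normal disc, and this area is $\cosh r-1$ or $\sinh^2r$ respectively.

Suppose $x$ lies in the tubes over both $Y_w$ and $Y_{w'}$. Then $D_{w'}$ comes within $2r$ of a point of $Y_w$, so $w'$ is not parallel to $w$. By Lemma \ref{lem:count}, a point therefore lies in at most $Cd^2n^C$ tubes. Integrating the number of tubes over $\Gamma_v\bs Y$ and unfolding gives the first inequality. For the second, let $Y=D_v$ and let $Y_w$ be the set of all clean points.
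\end{proof}

\begin{thm} \label{thm:bounded}
Only finitely many values of $(n,d)$ occur for reflective pairs.
\end{thm}
\begin{proof}
The exceptional cases have $d=1$ and $n\leq3$. In the other cases, Proposition \ref{prop:lower}, the symmetry $\mu_{vw}=\mu_{wv}$, and \eqref{eq:upper} give
\[ Q\leq\sum_{(v,w)}(m_v^2+m_w^2)\mu_{vw}\leq\tfrac83MQ. \]
So $M(n,d)\geq\frac38$. But $\cosh(\epsilon d)\geq(\cosh\epsilon)^d$, so $M(n,d)\to0$ as $n+d\to\infty$.
\end{proof}

\section{Narrow parts}

For the remaining values of $(n,d)$, the bound \eqref{eq:upper} is not small enough to give a contradiction. We will improve on it for pairs that are not narrow.

\subsection{Existence of narrow parts}

\begin{thm} \label{thm:narrow}
There is an absolute constant $R$ such that every reflective pair is $R$-narrow.
\end{thm}
\begin{proof}
By Theorem \ref{thm:bounded} we may fix $n$, $d$, and the choice between the orthogonal and unitary cases. Choose $\eta>0$ with $10M\sqrt\eta<1$. Say that $x\in D_v$ is \emph{$R$-good for $v$} if $\A(x,R)$ contains $\End_\F(v^\perp)$, extended by zero on $v$.

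\smallskip
\noindent\textbf{Step 1:} \emph{If a point is $R$-good for two distinct lines $v$ and $w$, then the pair is $R$-narrow.} The algebra contains the operators $\ip\cdot ba$ with $a,b$ both in $v^\perp$ or both in $w^\perp$. These two hyperplanes are not orthogonal to each other, since $N\geq3$. So products give the operators with $a$ in one hyperplane and $b$ in the other. The hyperplanes span $V_\infty$, and the claim follows.

\smallskip
\noindent\textbf{Step 2:} \emph{There is a number $R_1$, independent of the pair and of $v$, with the following property. Let $Y$ be the set of $x\in D_v$ such that $S(x,r)$ contains a line crossing $v$, but $x$ is not $R_1$-good for $v$. Then $\vol(\Gamma_v\bs Y)\leq\eta\mu_v$.}

Let $H$ be $SO(v^\perp)^0$ or $SU(v^\perp)$. It acts irreducibly on the real vector space $Z$ of traceless self-adjoint operators on $v^\perp$. For $w$ crossing $v$, the operator $(1-p_v)p_w(1-p_v)$ on $v^\perp$ has rank one and trace $1-t(v,w)\in(0,1]$. Its operator norm at $x\in D_v$ is $2\sinh^2\rho(x,w)+1-t(v,w)$. So its traceless part $q_w\in Z$ is nonzero, and
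\[ \bigl|\,\|q_w\|_x-2\sinh^2\rho(x,w)\bigr|\leq2. \]
Fix $o\in D_v$, and apply Lemma \ref{lem:density} to the sets
\[ X_g=\bigl\{gq_wg^{-1}/(2\cosh^2r)\bigm| w\text{ crosses }v\bigr\},\qquad g\in H/\Gamma_v. \]
We obtain $R_1$ such that, outside a set of points $x=g^{-1}o$ of volume at most $\eta\mu_v$, either $S(x,r)$ has no line crossing $v$, or the $q_w$ with $w\in S(x,R_1)$ span $Z$. The algebra $\A(x,R_1)$ contains $1-p_v$. So in the second case it contains all self-adjoint operators on $v^\perp$. These generate $\End_\F(v^\perp)$ as a real algebra, because $\dim v^\perp\geq2$.

\smallskip
\noindent\textbf{Step 3:} Put $R=\max(R_0,R_1+r)$, and suppose the pair is not $R$-narrow. Call an ordered crossing pair $(v,w)$ \emph{bad} if at least half of $\Gamma_{vw}\bs D_{vw}$ is not $R$-good for $v$. By Step 1, at least one of $(v,w)$ and $(w,v)$ is always bad.

Let $Y_w$ be the set of clean points of $D_{vw}$ that are not $R$-good for $v$. If $(v,w)$ is bad, then $Y_w$ has volume at least $\mu_{vw}/4$ modulo $\Gamma_{vw}$. A point of $D_v$ within $r$ of a point of $Y_w$ is not $R_1$-good for $v$, so it lies in the set $Y$ of Step 2. Lemma \ref{lem:tubes} now gives
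\[ \sum_{w\,:\,(v,w)\text{ bad}}\mu_{vw}\leq4M\eta\,\mu_v. \]
By the Cauchy--Schwarz inequality and \eqref{eq:upper},
\[ \begin{aligned}
\sum_{(v,w)}|m_vm_w|\mu_{vw}&\leq2\sum_{(v,w)\text{ bad}}|m_vm_w|\mu_{vw}\\
&\leq2\Bigl(\sum_{(v,w)\text{ bad}}m_v^2\mu_{vw}\Bigr)^{1/2}\Bigl(\sum_{(v,w)}m_w^2\mu_{vw}\Bigr)^{1/2}\\
&\leq2\,(4M\eta Q)^{1/2}\bigl(\tfrac43MQ\bigr)^{1/2}\leq5M\sqrt\eta\,Q<\tfrac12Q.
\end{aligned} \]
This contradicts Proposition \ref{prop:lower}.
\end{proof}

\subsection{Finiteness}

\begin{prop} \label{prop:orders}
There is a finite set of triples $(E,V,\mathfrak O)$, with $\mathfrak O$ an order in $\End_E(V)$, that has the following property. After rescaling the form, every reflective pair is isomorphic to a pair $(L,W)$ in one of these spaces $V$, with $\mathfrak O\subset\OO_E[W]$.
\end{prop}
\begin{proof}
The numbers $n$, $d$ and $c$ are bounded, and we can choose $x$ with $\A(x,R)=\End_\F(V_\infty)$. This algebra is spanned over $\R$ by the words of length at most $2N^2$ in the $p_v$ with $v\in S(x,R)$. The trace of such a word lies in $E$, and has bounded denominator by \eqref{eq:integral}. It is bounded at every archimedean place, since $p_v$ has norm at most $\cosh2R$ at $x$ and norm $1$ at the definite places. So all these traces belong to one finite set of algebraic numbers, independent of the pair. Let $E_0\subset E$ be the field generated by the traces that occur for our pair.

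No proper nonzero subspace is stable under all the $p_v$ with $v\in S(x,R)$. So we can choose independent lines $v_1,\dots,v_N\in S(x,R)$ one at a time, such that each $v_i$ with $i>1$ is not orthogonal to some earlier $v_{j(i)}$. Take a nonzero $e_1\in v_1\cap V$, and rescale the form so that $\ip{e_1}{e_1}=1$. Put $e_i=p_{v_i}e_{j(i)}$. This is a basis of $V$, and $e_i=P_ie_1$ for a word $P_i$ of length less than $N$. The Gram matrix has entries
\[ \ip{e_i}{e_j}=\tr(p_{v_1}P_j^*P_i), \]
which are among the traces above.

We claim that $E=E_0$. An embedding $E\to\C$ that fixes $E_0$ fixes the Gram matrix, which is indefinite. So it is the given embedding or its complex conjugate. In the unitary case the traces span $\C$ over $\R$, so complex conjugation does not fix $E_0$. This proves the claim.

There are thus finitely many possibilities for $E$ and the Gram matrix, and these determine $V$ and the projections $p_{v_i}$. The projections generate $\End_E(V)$, since $P_ip_{v_1}P_j^*=\ip\cdot{e_j}e_i$. We let $\mathfrak O$ be the $\OO_E$-algebra generated by the $cp_{v_i}$. It lies in $\OO_E[W]\subset\End(L)$, so it is an order.
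\end{proof}

\begin{thm} \label{thm:main}
There are only finitely many similarity classes of reflective lattices.
\end{thm}
\begin{proof}
After rescaling, a reflective lattice is an $\mathfrak O$-stable lattice in $V$, for one of the triples in Proposition \ref{prop:orders}. By the Jordan--Zassenhaus theorem, such lattices fall into finitely many isomorphism classes of $\mathfrak O$-modules. An isomorphism between two of them commutes with $\End_E(V)$. So it is multiplication by an element of $E^\times$, and the two lattices are similar.
\end{proof}

Recall that an arithmetic group is a subgroup of $G$ commensurable with the image of $U(L_0)$ for some lattice $L_0$. We call it \emph{reflective} if the mirrors of its reflections support the nonzero divisor of a modular form.

\begin{thm} \label{thm:groups}
There is a finite list of arithmetic groups such that every reflective arithmetic group is conjugate to a subgroup of a member of the list. In particular, only finitely many conjugacy classes of maximal arithmetic groups are reflective.
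\end{thm}
\begin{proof}
Let $\Gamma'$ be a reflective arithmetic group. Let $W$ be generated by the reflections of $V_\infty$ whose images lie in $\Gamma'$. By Borel density and the Skolem--Noether theorem, every isometry that represents an element of $\Gamma'$ is a scalar multiple of an element of $GL(V)$. An eigenvalue of multiplicity $N-1\geq2$ of an element of $GL(V)$ lies in $E$, so $W\subset GL(V)$.

The determinants of elements of $W$ are roots of unity. So if an element of $W$ is a scalar multiple of an element of $U(L_0)$, the scalar is a unit and the element preserves $L_0$. Hence $W\cap U(L_0)$ has finite index in $W$, and $L=\sum_{g\in W}gL_0$ is a lattice. Since $\Gamma'$ normalizes $W$, the pair $(L,W)$ is reflective.

An order lies in only finitely many orders. By Proposition \ref{prop:orders}, there are therefore finitely many possibilities for $(E,V,\OO_E[W])$, up to rescaling and isomorphism. The normalizer of $\OO_E[W]$ in $G$ contains $\Gamma'$. It is discrete, because it acts faithfully on this order and acts through compact groups at the definite places. So it contains $\Gamma'$ with finite index, and is arithmetic. These normalizers form the list.
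\end{proof}

\noindent\textbf{Remark:} Suppose an arithmetic group contains a reflection, and the divisor class group of its Baily--Borel compactification has rank one. Then a multiple of the image of a mirror is linearly equivalent to a multiple of $\lambda$, so the group is reflective. Theorem \ref{thm:groups} therefore applies to all such quotients, for instance those that are weighted projective spaces.

\subsection{Genus zero groups}

Let $\Gamma_0$ be an arithmetic Fuchsian group whose compactified quotient $X$ has genus zero. Let $V$ be the associated quaternion algebra, with its reduced norm. This is a quadratic space of the kind we have considered, with $n=2$ and $D=\HH\times\HH$. The group $(\Gamma_0\times\Gamma_0)\rtimes\Z/2\Z$, in which $\Z/2\Z$ exchanges the factors, is arithmetic. The graphs of the elements of $\Gamma_0$ are mirrors of this group.

A suitable power of $\lambda$ descends to a bundle $\OO(j,j)$ on $X\times X\cong\mathbb P^1\times\mathbb P^1$, with $j>0$. This bundle has a section whose divisor is $j$ times the diagonal. The pullback of that section is a modular form that vanishes exactly on the graphs, so the group is reflective. When $\Gamma_0$ is the group of a McKay--Thompson series, one may use instead the denominator function $T_g(\sigma)-T_g(\tau)$ of \cite{C12}.

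Thus Theorem \ref{thm:groups} contains the theorem of Long, Maclachlan and Reid \cite{LMR06} that there are finitely many conjugacy classes of maximal arithmetic Fuchsian groups of genus zero. Their proof uses a lower bound for the first eigenvalue of the Laplacian, and we have not needed such a bound.

\section{Open problems}

\begin{enumerate}
\item Which dimensions and fields actually occur? Making our bounds explicit would require a quantitative form of Lemma \ref{lem:density}, and an explicit height gap for groups generated by three reflections. One would like to know the largest $n$ for which there is a compact example, and the largest $n$ in the unitary case.

\item The degree identity behind Lemma \ref{lem:degree} does not depend on arithmeticity, but Proposition \ref{prop:orders} does. Are there only finitely many commensurability classes of non-arithmetic lattices in $PU(n,1)$, $n\geq2$, whose mirrors support the divisor of an automorphic form?

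\item Over $\Q$, a reflective form is linked to a Lie algebra by its product expansion at a cusp. When $K\neq\Q$ there is no cusp, although the previous section shows that reflective forms exist. Do they count anything, and does any of the finitely many lattices come with a distinguished finite group, as in moonshine?
\end{enumerate}

\end{document}
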